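# Tame functions of smooth curves and the sharp regularity of roots of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an $\alpha$-Hölder function that is semialgebraic or, more generally, definable in an o-minimal structure. We prove that the composition of $F$ with a smooth curve is no more singular than $|t|^\alpha$, in a sharp weak-type sense and to every order that the smoothness of the curve allows. For roots of polynomials this solves the endpoint problem of Parusiński and Rainer and gives the sharp thresholds in the whole fractional Sobolev scale. It also gives absolutely continuous lifts over the invariants of every complex reductive group. For real-rooted polynomials we prove a second-order Bronshtein theorem: the sum of the $l$ largest roots is semiconvex, in any number of parameters.

## 1. Introduction

Let $P_a(Z)=Z^n+\sum_{j=1}^n a_jZ^{n-j}$, $n\ge2$, have coefficients depending smoothly on parameters.

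### Known results

**Complex roots.** Ghisi and Gobbino [GG] found the optimal regularity of radicals. Their result implies that if $g\in C^{n-1,1}$, then a continuous solution of $Z^n=g(t)$ has derivative in the weak Lebesgue space $L^{n/(n-1),\infty}$.

Answering a question of Spagnolo, Parusiński and Rainer [PR16] proved that the continuous roots of any sufficiently smooth curve of polynomials are absolutely continuous. In [PR18] they showed that $C^{n-1,1}$ coefficients give $W^{1,p}$ roots for all $p<n/(n-1)$. Open Problems 1 and 2 of that paper ask for a scale-invariant estimate and for the weak-type endpoint. The later stability results [PR24, PR26] rest on the same non-endpoint estimate.

**Lifting.** The theorem of [PR18] was extended in [PR21] to lifting over the invariants of finite groups. For reductive groups, [PR21] covers polar representations and curves in the stable locus.

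**Real roots.** Call $P_a$ *hyperbolic* if all its roots are real. Bronshtein [Br] proved that $C^{n-1,1}$ coefficients then give locally Lipschitz roots. In one parameter, $C^n$ coefficients allow a $C^1$ choice of the roots, and $C^{2n}$ coefficients allow a twice differentiable choice [COP]. In general no $C^{1,\gamma}$ choice exists, even for $C^\infty$ coefficients [BBCP].

Convexity of the sum of the largest roots is known for a fixed Gårding hyperbolic polynomial, for example for Hermitian matrices [Gå, BGLS]. In that setting Rainer [Ra] deduced that the roots are differences of convex functions and admit $W^{2,1}$ choices along curves.

### New results

"Definable" refers to a fixed o-minimal expansion of the real field [vdD]. Semialgebraic and globally subanalytic sets are the main examples.

For $s>1$ put $k=\lceil s\rceil-1$ and $\mathcal C^s=C^{k,s-k}$. Thus $\mathcal C^n=C^{n-1,1}$. Let $[a]_s$ be the $(s-k)$-Hölder constant of $a^{(k)}$. On a compact interval $I$ set
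$$M_s(a)=\|a'\|_\infty+|I|^{s-1}[a]_s .$$
For $q>0$ write $\|f\|_{q,\infty}=\sup_{\mu>0}\mu\,|\{|f|>\mu\}|^{1/q}$. We measure regularity of order $\sigma>0$ by a Calderón-type maximal function (see [DS]):
$$\mathcal N_\sigma u(t)=\inf_{\deg p<\sigma}\ \sup_{x\in I\setminus\{t\}}\frac{|u(x)-p(x)|}{|x-t|^\sigma},$$
where $p$ ranges over polynomials. For continuous $u$ it is lower semicontinuous.

A *selection* of functions $f_1,\dots,f_n$ is a function $u$ with $u(t)\in\{f_1(t),\dots,f_n(t)\}$ for all $t$.

**Theorem A.** *Let $X\subset\mathbb R^N$, and let $F=(F_1,\dots,F_n):X\to\mathbb R^n$, $n\geq1$, be definable and $\alpha$-Hölder, with $0<\alpha\le1$. Let $s>1$ and put*
$$\sigma=s\alpha,\qquad q=\frac1{\sigma-\alpha}.$$
*There is $C=C(F,\alpha,s)$ such that for every compact interval $I$, every $\mathcal C^s$ curve $a:I\to X$, and every continuous selection $u$ of $F_1\circ a,\dots,F_n\circ a$,*
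$$\|\mathcal N_\sigma u\|_{q,\infty}\le C\,M_s(a)^\alpha .$$

The curve need not be definable. It may oscillate and meet the singularities of $F$ to infinite order.

**Corollary A′.** *In the setting of Theorem A:*

1. *If $s=1/\alpha$, then $u$ is absolutely continuous and $\|u'\|_{1/(1-\alpha),\infty}\le CM_s(a)^\alpha$.*
2. *If $s=1/\alpha$, $a$ is instead a $\mathcal C^s$ map on a compact box in $\mathbb R^D$, and $u$ is a continuous selection on an open subset $U$ of the box, then $u\in W^{1,1}(U)$ and $\nabla u\in L^{1/(1-\alpha),\infty}(U)$.*
3. *For any $s>1$, we have $u\in W^{\beta,r}(I)$ whenever $1\le r<\infty$ and $0<\beta<\min\{s\alpha,\ \alpha+1/r\}$.*

*The bounds are uniform for $a$ in bounded subsets of $\mathcal C^s$.*

By the Łojasiewicz inequality, these results apply to every continuous semialgebraic or subanalytic function on a compact set. Examples are the spectral radius, continuous solution maps of polynomial systems, and continuous value functions of polynomial optimization problems. For roots we obtain the following.

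**Theorem B.** *Let $s>1$, $a_j\in\mathcal C^s(I,\mathbb C)$, and $R=\max_j\|a_j\|_\infty^{1/j}$. Every continuous root $\lambda$ of $P_a$ satisfies*
$$\|\mathcal N_{s/n}\lambda\|_{\frac n{s-1},\infty}\le C(n,s)\max_j\big(R^{n-j}M_s(a_j)\big)^{1/n}.$$
*It belongs to $W^{\beta,r}(I)$ for $1\le r<\infty$ and $0<\beta<\min\{\frac sn,\frac1n+\frac1r\}$. For $s=n$,*
$$\|\lambda'\|_{\frac n{n-1},\infty}\le C(n)\max_j R^{1-j/n}\Big(\|a_j'\|_\infty+|I|^{n-1}\operatorname{Lip}\big(a_j^{(n-1)}\big)\Big)^{1/n}.\tag{1.1}$$

Estimate (1.1) is invariant under rescaling of $t$ and of $Z$, and for radicals it is the estimate of [GG]. It solves Open Problems 1 and 2 of [PR18]. For $s>n$ the theorem goes beyond one derivative. For example, $C^{n,1}$ coefficients give $\lambda'\in W^{\beta,1}$ for all $\beta<1/n$.

The exponents are sharp:

- For $Z^n=t$ on $[0,1]$, scaling gives $\mathcal N_{s/n}\lambda(t)\ge ct^{-(s-1)/n}$. So weak type cannot be replaced by strong type. This root is not in $W^{\beta,r}$ for $\beta>1/n+1/r$.
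- The equations $Z^n=\varepsilon^se^{it/\varepsilon}$, $0<\varepsilon<1$, have coefficients bounded in $\mathcal C^s$. Their roots are unbounded in $W^{\beta,r}$ for $\beta>s/n$.

**Theorem C (second-order Bronshtein theorem).** *Let $P_{a(x)}$ be hyperbolic for $x$ in the ball $B_2\subset\mathbb R^D$, with $\|a_j\|_{C^{2n-1,1}(B_2)}\le R^j$. Let $\lambda_1\ge\dots\ge\lambda_n$ be its roots. Then for each $l$ the function*
$$\lambda_1(x)+\dots+\lambda_l(x)+C(n,D)\,R\,|x|^2$$
*is convex on $B_1$. Hence each $\lambda_i$ is a difference of convex functions there, and its Hessian is a Radon measure. If $D=1$, every differentiable root belongs to $W^{2,1}_{\rm loc}$.*

For $n=2$ the convexity statement follows from the Fefferman–Phong decomposition into squares [FP]. The class $W^{2,1}$ is optimal by [BBCP].

The order $2n$ is also optimal for this estimate. Let $\mathsf T_n$ be the Chebyshev polynomial and $w=\varepsilon^{s/n}$. The polynomials $2^{1-n}w^n\big(\mathsf T_n(Z/w)-\frac12\sin(t/\varepsilon)\big)$ are monic, hyperbolic and bounded in $\mathcal C^s$. The derivatives of their roots have variation of order $\varepsilon^{s/n-2}$.

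Theorem C implies that the characteristic roots of any weakly hyperbolic operator with smooth coefficients have locally bounded, divergence-free Hamilton fields of class $BV_{\rm loc}$. This is the regularity required by Ambrosio's theory of flows [Am].

**Theorem D.** *Let $V$ be a finite-dimensional rational representation of a complex reductive group $G$. Let $\pi:V\to\mathbb C^N$ be given by homogeneous generators of $\mathbb C[V]^G$. There is $s>1$ such that every $\mathcal C^s$ curve $a:I\to\pi(V)$ has an absolutely continuous lift $v:I\to V$, with $\pi\circ v=a$ and $v'\in L^{s/(s-1),\infty}$.*

We do not determine the best $s$ in Theorem D.

### Method

We use neither resolution of singularities nor splitting of polynomials, and we do not use [GG]. As in Yomdin's work [YC], we compare a smooth curve with its Taylor polynomials. The main new step is Proposition 3. It shows that a singularity cannot be moved far in time by a small perturbation of the curve. Quasi-convexity of definable sets then limits how often the curve can meet such singularities. When $\sigma$ is an integer, a martingale inequality removes a logarithmic loss. Theorem C has a separate proof, based on the maximum principle.

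## 2. Preliminaries

### Facts from o-minimal geometry

**(O1)** Every o-minimal expansion of the real field has an o-minimal expansion in which $\exp$ is definable [Sp]. So we may assume that all real powers are definable.

**(O2)** In a definable family of subsets of $\mathbb R$, the number of connected components is bounded. For a definable family of functions $\mathbb R\to\mathbb R$ and any $m$, each member is $C^m$ and monotone on each interval complementary to a uniformly bounded number of points [vdD].

**(O3)** For a definable family of subsets of a Euclidean space there are constants $\kappa,\Gamma$ with the following property. Each member is a union of at most $\kappa$ pieces, and any two points $x,y$ of a piece are joined inside it by a path of length at most $\Gamma|x-y|$. This is the quasi-convex decomposition with parameters of Kurdyka and Parusiński [KP]; see also [Ko].

### Normalization

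In §§2–4 we prove Theorem A. We may assume that each $F_i$ has Hölder constant at most $1$. The definable function $\inf_{y\in X}(F_i(y)+|x-y|^\alpha)$ extends $F_i$ to $\mathbb R^N$ with the same bound. The two sides of the estimate scale alike under affine changes of $t$, so let $I=[0,1]$. If $M_s(a)=0$, then $u$ is constant and there is nothing to prove.

Otherwise, extend $a$ by its Taylor polynomials at $0$ and $1$, and multiply $a-a(0)$ by a fixed cutoff function. By the usual interpolation inequalities, this extends $a$ to $\mathbb R$ so that it is constant outside $[-1,2]$ and satisfies $\|a'\|_\infty,[a]_s\le c$, where $c=C(s,N)M_s(a)$. Extend $u$ on each side of $I$ by following a branch $F_i\circ a$ that agrees with it at the endpoint.

Replace $a$ by $a/c$, $u$ by $c^{-\alpha}u$, and $F$ by $F^c=c^{-\alpha}F(c\,\cdot)$. The components of $F^c$ still have Hölder constant at most $1$. Now
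$$\|a'\|_\infty\le1,\qquad[a]_s\le1,$$
and $u$ is a continuous selection of $\mathbf u=(u_1,\dots,u_n)=F^c\circ a$. We must show $\|\mathcal N_\sigma u\|_{q,\infty}\le C$. All constants below are independent of $c$, $a$ and $u$.

Let $T_b$ be the Taylor polynomial of $a$ at $b$ of degree $k$, and let $e_b=a-T_b$. Then
$$e_b(b)=0,\qquad|e_b'(x)|\le|x-b|^{s-1}.\tag{2.1}$$
Let $\mathcal G$ be the definable family of all maps $F^c\circ T$, where $c>0$ and $T:\mathbb R\to\mathbb R^N$ is a polynomial of degree at most $k$.

### The defect

Put $m=\lfloor\sigma\rfloor+1$. For a compact interval $J$ and a continuous map $f:J\to\mathbb R^n$, let $E(f,J)$ be the largest of the numbers
$$\inf_{\deg p<m}\max_J|f_i-p|,\qquad\max_J|f_i-f_j|-2\min_J|f_i-f_j|\qquad(1\le i,j\le n).$$
The numbers of the second kind detect places where a selection might change branch. Write $E(f;t,h)=E(f,[t-h,t+h])$.

The defect increases with $J$, vanishes for constant $f$, and satisfies
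$$|E(f,J)-E(g,J)|\le6\max_i\max_J|f_i-g_i|.\tag{2.2}$$
It is continuous in $(t,h)$ for $h>0$. On $\mathcal G$ it is a definable function of $t$, $h$ and the parameters.

**Lemma 1.** *Let $v$ be a continuous selection of continuous functions $f_1,\dots,f_n$ on an interval $J$. Call $i$ used if $v=f_i$ somewhere in $J$. Any two used indices are joined by a chain of at most $n-1$ steps $i\to j$, for each of which $f_i=f_j$ somewhere in $J$. If $J$ is compact, then*
$$\operatorname{osc}_Jv\le\sum_i\operatorname{osc}_Jf_i,\qquad\inf_{\deg p<m}\max_J|v-p|\le nE(f,J).$$

*Proof.* The relatively closed sets $\{v=f_i\}$ cover the connected set $J$. So the intersection graph of the nonempty ones is connected, which gives the chains. The interval $v(J)$ is covered by the intervals $f_i(J)$, which gives the first inequality. At each step of a chain we have $\max_J|f_i-f_j|\le E(f,J)$. Hence $|v-f_i|\le(n-1)E(f,J)$ on $J$ for any used $i$, which gives the second. ∎

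## 3. The main estimate

**Lemma 2.** *For every $\varepsilon>0$ there is $L\ge2$ with the following property. If $g\in\mathcal G$, $B>0$ and $E(g;t,Lh)\le L^\sigma B$, then $E(g;t',2h)\le\varepsilon B$ for some $t'\in[t+h,t+Lh]$.*

*Proof.* By (O2) there is $\nu$, depending only on $\mathcal G$ and $m$, such that $(t,t+Lh)$ contains an open interval $J$ of length $Lh/\nu$ on which all $g_i$ are $C^m$ and all $|g_i^{(m)}|$ and $|g_i-g_j|$ are monotone. Let $J'$ be the closed middle third of $J$.

Let $x\in J'$. On one of the outer thirds, $|g_i^{(m)}|\ge|g_i^{(m)}(x)|$. Take an $m$-th difference there with step $\delta=|J|/(4m)$. It annihilates polynomials of degree less than $m$, so
$$\delta^m|g_i^{(m)}(x)|\le2^mL^\sigma B.$$
Therefore, on each subinterval of $J'$ of length $4h$, the function $g_i$ is within $(16m\nu)^mL^{\sigma-m}B$ of a polynomial of degree less than $m$. Since $m>\sigma$, this is at most $\varepsilon B$ for large $L$.

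Choose $\lfloor L/(12\nu)\rfloor$ non-overlapping closed intervals of length $4h$ in $J'$. For $w=|g_i-g_j|$, call one of them bad if $\max w>2\min w+\varepsilon B$ on it. If $r\ge1$ of them are bad, the monotonicity of $w$ and the hypothesis give
$$2^r\min_{J'}w+(2^r-1)\varepsilon B\le\max_{J'}w\le2\min_{J'}w+L^\sigma B.$$
So at most $n^2\log_2(1+L^\sigma/\varepsilon)$ intervals are bad for some pair $i,j$. For large $L$, some interval is bad for no pair. Its center is the required $t'$. ∎

Define
$$u^\#(t)=\sup_{h>0}h^{-\sigma}E(\mathbf u;t,h).$$

**Proposition 3.** *There are constants $C,\mu_0$ such that $|\{t\in\mathbb R:u^\#(t)>\mu\}|\le C\mu^{-q}$ for all $\mu\ge\mu_0$.*

*Proof.* **Step 0: constants.** Put $\varepsilon=2^{-\sigma-3}$, and take $L$ from Lemma 2 applied with $\varepsilon/2$. Given $c,\mu,\eta>0$, a point $b\in\mathbb R$ and a polynomial curve $T$ of degree at most $k$, write $g_z=F^c\circ(T+z)$ for $z\in\mathbb R^N$. Let $S$ be the set of $(\tau,z)\in(0,\infty)\times\mathbb R^N$ such that, with $h=\eta\tau$,
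$$E(g_z;b+\tau,h)\ge7\varepsilon\mu h^\sigma,\qquad E(g_z;b+\tau,Lh)\le2L^\sigma\mu h^\sigma.\tag{3.1}$$
The sets $\widetilde S=\{(\tau^s,z):(\tau,z)\in S\}$ form a definable family with parameters $(c,\mu,\eta,b,T)$. Let $\kappa,\Gamma$ be its constants from (O3).

Now fix $A$ so large that
$$6\big(2^{s-1}LA^{1-s}\big)^\alpha\le\varepsilon,\qquad\varepsilon^{1/\alpha}A^{s-1}>2\cdot4^sL\Gamma,\qquad A\ge2\cdot6^q.\tag{3.2}$$
Set $\eta=A\mu^{-q}$. Choose $\mu_0\ge6$ so that $L\eta\le1$ for $\mu\ge\mu_0$. Since $q(s-1)=1/\alpha$,
$$(\mu h^\sigma)^{1/\alpha}=A^{s-1}\eta\,\tau^s\qquad\text{when }h=\eta\tau.\tag{3.3}$$

Let $\Omega=\{u^\#>\mu\}$. For $t\in\Omega$ let $\ell(t)$ be the largest $h$ with $E(\mathbf u;t,h)\ge\mu h^\sigma$. By (2.2) we have $E(\mathbf u;t,h)\le6h^\alpha$. So $\ell$ is well defined and upper semicontinuous, and $\ell\le(6/\mu)^q\le1$. In particular $\Omega\subset[-2,3]$.

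For $b\in\mathbb R$ put
$$Y_b=\{\tau>0:\ b+\tau\in\Omega,\ \ \ell(b+\tau)\le\eta\tau\le2\ell(b+\tau)\}.$$
We shall prove that
$$\int_{Y_b}\frac{d\tau}\tau\le\kappa L\eta.\tag{3.4}$$
Fix $b$, take $T=T_b$ in the definition of $S$, and write $e=e_b$.

**Step 1: if $\tau\in Y_b$, then $(\tau,e(b+\tau))\in S$.** Put $t=b+\tau$, $h=\eta\tau$ and $z=e(t)$. Since $\ell(t)\le h\le2\ell(t)$, the definition of $\ell$ gives
$$E(\mathbf u;t,h)\ge2^{-\sigma}\mu h^\sigma=8\varepsilon\mu h^\sigma,\qquad E(\mathbf u;t,Lh)\le L^\sigma\mu h^\sigma.$$
The interval $[t-Lh,t+Lh]$ lies in $[b,b+2\tau]$. On it, (2.1) and (3.3) give
$$|a(x)-T(x)-z|=|e(x)-e(t)|\le(2\tau)^{s-1}Lh=2^{s-1}LA^{1-s}(\mu h^\sigma)^{1/\alpha}.$$
By the Hölder condition, (2.2) and (3.2), replacing $\mathbf u$ by $g_z$ changes each of the two defects by at most $\varepsilon\mu h^\sigma$. This proves (3.1).

**Step 2: barriers.** We claim that for every $(\tau,z)\in S$ there is $\tau'\in[(1+\eta)\tau,(1+L\eta)\tau]$ such that
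$$(\tau',z')\in S\quad\Longrightarrow\quad|z'-z|\ge\varepsilon^{1/\alpha}A^{s-1}\eta\,\tau^s.\tag{3.5}$$
Let $h=\eta\tau$. Lemma 2 with $B=2\mu h^\sigma$ gives $\tau'$ in this range with
$$E(g_z;b+\tau',2h)\le\varepsilon\mu h^\sigma.$$
If $(\tau',z')\in S$, then (3.1) and $h\le\eta\tau'\le2h$ give
$$E(g_{z'};b+\tau',2h)\ge7\varepsilon\mu h^\sigma.$$
By (2.2), $|z'-z|^\alpha\ge\varepsilon\mu h^\sigma$. By (3.3), this is (3.5).

**Step 3: paths in $S$ are long.** Consider a continuous path in $S$ from $(\tau_0,z_0)$ to $(\tau_*,z_*)$, where $\tau_*\ge(1+L\eta)\tau_0$. We choose successive points on it.

Suppose $(\tau_j,z_j)$ has been chosen and $(1+L\eta)\tau_j\le\tau_*$. Let $\tau_{j+1}$ be its barrier from Step 2. By continuity, the path later passes through a point $(\tau_{j+1},z_{j+1})$.

Since $\tau_{j+1}\ge(1+\eta)\tau_j$, this process stops at some index $r\ge1$. At that point $\tau_*<(1+L\eta)^2\tau_{r-1}$. Using $(1+x)^{2s}-1\le4^sx$ for $0\le x\le1$, we get
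$$\tau_*^s-\tau_0^s=\sum_{j<r-1}(\tau_{j+1}^s-\tau_j^s)+(\tau_*^s-\tau_{r-1}^s)\le4^sL\eta\sum_{j<r}\tau_j^s.$$
Hence (3.5) and (3.2) give
$$\sum_{j<r}|z_{j+1}-z_j|>2\Gamma(\tau_*^s-\tau_0^s).\tag{3.6}$$

**Step 4: proof of (3.4).** By Step 1, the map $\gamma(\tau)=(\tau^s,e(b+\tau))$ sends $Y_b$ into $\widetilde S$. By (2.1),
$$|\gamma(\tau_*)-\gamma(\tau_0)|\le2(\tau_*^s-\tau_0^s)\qquad\text{for }0<\tau_0<\tau_*.$$
Suppose these two points lie in the same piece of $\widetilde S$. Then they are joined in $\widetilde S$ by a path of length at most $2\Gamma(\tau_*^s-\tau_0^s)$. By (3.6), this forces $\tau_*<(1+L\eta)\tau_0$. So $Y_b$ is covered by at most $\kappa$ intervals of the form $[\tau,(1+L\eta)\tau]$, and (3.4) follows.

**Step 5: averaging over $b$.** Every $\tau\in Y_b$ satisfies $\tau\le2\cdot6^q/A\le1$. So $Y_b$ is empty unless $b\in[-3,3]$. By Fubini's theorem,
$$|\Omega|\log2=\int_\Omega\int_{\ell(t)/\eta}^{2\ell(t)/\eta}\frac{d\tau}\tau\,dt=\int_{-3}^3\int_{Y_b}\frac{d\tau}\tau\,db\le6\kappa LA\,\mu^{-q}.\qquad∎$$

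## 4. Proof of Theorem A

### Non-integer order

Let $t\in[-1,2]$ satisfy $u^\#(t)<\infty$, and put $h_j=3\cdot2^{-j}$. By Lemma 1 there are polynomials $p_j(x)=\sum_{i<m}c_{j,i}(x-t)^i$ with
$$|u-p_j|\le n\,u^\#(t)h_j^\sigma\quad\text{on }[t-h_j,t+h_j].\tag{4.1}$$
Equivalence of norms on polynomials gives $|c_{j+1,i}-c_{j,i}|\le Cu^\#(t)h_j^{\sigma-i}$. So for $i<\sigma$ the limit $c_i=\lim_jc_{j,i}$ exists, and $|c_{j,i}-c_i|\le Cu^\#(t)h_j^{\sigma-i}$.

Take $p(x)=\sum_{i<\sigma}c_i(x-t)^i$, and use (4.1) when $h_{j+1}<|x-t|\le h_j$. For $t\in I$ we obtain
$$\mathcal N_\sigma u(t)\le\begin{cases}Cu^\#(t)&\text{if }\sigma\notin\mathbb N,\\ Cu^\#(t)+\sup_j|c_{j,d}|&\text{if }\sigma=d\in\mathbb N.\end{cases}\tag{4.2}$$
With Proposition 3, this proves Theorem A when $\sigma\notin\mathbb N$.

### A martingale inequality

For integer $\sigma$ more is needed, since a function in the Zygmund class can be nowhere differentiable. In our situation the difference quotients at a point oscillate only a bounded number of times as the scale decreases. We exploit this by the good-$\lambda$ method of Burkholder and Gundy [BG].

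**Lemma 4.** *Let $(f_j)_{j\ge0}$ be a real martingale for a filtration $(\mathcal F_j)$, and let $W\ge0$ be a random variable. Assume that, almost surely:*

1. *$|f_0|\le W$, and $|f_{j+1}-f_j|\le w_j\le W$, where $w_j$ is $\mathcal F_j$-measurable;*
2. *there is a real sequence $(\psi_j)$ with $|f_j-\psi_j|\le W$, and a partition of the indices into at most $\nu$ blocks of consecutive integers on each of which $(\psi_j)$ is monotone.*

*Then $f^*=\sup_j|f_j|$ satisfies $\|f^*\|_{q,\infty}\le C(\nu,q)\|W\|_{q,\infty}$ for every $q>0$.*

*Proof.* Fix an integer $r\geq1$ with $2r^{2\nu}(2/3)^r\le2^{-q-1}$. Given $\mu>0$, put $\theta=\mu/(2r+1)$. Let $\tilde f$ be $f$ stopped at the first $j$ with $w_j>\theta$. This martingale has increments at most $\theta$, and it equals $f$ on the event $H=\{W<\theta/2\}$.

Let $\rho_0$ be the first $j$ with $|\tilde f_j|>\mu$. Let $\rho_{i+1}$ be the first $j>\rho_i$ with $|\tilde f_j-\tilde f_{\rho_i}|\ge\theta$. Each completed step $\tilde f_{\rho_{i+1}}-\tilde f_{\rho_i}$ has modulus between $\theta$ and $2\theta$.

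Condition on $\mathcal F_{\rho_i}$, with $\rho_i<\infty$. The martingale $\tilde f_{j\wedge\rho_{i+1}}-\tilde f_{\rho_i}$, $j\ge\rho_i$, is bounded by $2\theta$, so it has a limit with mean zero. Hence the next step is completed with a prescribed sign with conditional probability at most $2/3$. Therefore $r$ steps are completed with a prescribed sequence of signs with probability at most $(2/3)^r\,\mathbb P(f^*>\mu)$.

On $H\cap\{f^*>2\mu\}$ at least $r$ steps are completed. Otherwise we would have
$$f^*\le(\mu+\theta)+2(r-1)\theta+\theta\le2\mu.$$
On $H$, each step has the sign of the corresponding increment of $\psi$. Steps within one block have the same sign, and at most $\nu-1$ steps join different blocks. So the signs change fewer than $2\nu$ times. There are at most $2r^{2\nu}$ such sign sequences of length $r$. Hence
$$\mathbb P(f^*>2\mu)\le2^{-q-1}\,\mathbb P(f^*>\mu)+\mathbb P(W\ge\theta/2).$$
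The finite quantity $\Phi(y)=\sup_{\mu\le y}\mu^q\,\mathbb P(f^*>\mu)$ therefore satisfies
$$\Phi(y)\le\Phi(2y)\le\tfrac12\Phi(y)+C\|W\|_{q,\infty}^q.$$
The lemma follows on letting $y\to\infty$. ∎

### Integer order

Let $\sigma=d\in\mathbb N$. Equip $[0,1)^d$ with Lebesgue measure and the dyadic filtration, and put
$$t(\omega)=-1+\tfrac3d(\omega_1+\dots+\omega_d).$$
The distribution of $t(\omega)$ has a bounded density, and this density has a positive lower bound on $[0,1]$.

Write $\Delta_\delta u(x)=u(x+\delta)-u(x)$ and $\delta_j=h_j/d$. On a dyadic cube $Q$ of generation $j$ with lowest corner $\omega_Q$, define
$$f_j=\delta_j^{-d}\,\Delta_{\delta_j}^du\big(t(\omega_Q)\big).$$
The identity
$$\Delta_{2\delta}^du(x)=\sum_{\epsilon\in\{0,1\}^d}\Delta_\delta^du\big(x+(\epsilon_1+\dots+\epsilon_d)\delta\big)$$
shows that $(f_j)$ is a martingale. We verify the hypotheses of Lemma 4 with $W(\omega)=C\big(1+u^\#(t(\omega))\big)$. By Proposition 3, $\|W\|_{q,\infty}\le C$.

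*Hypothesis 1.* Let $\omega\in Q$ and $t=t(\omega)$. Consider the value of $f_j$ on $Q$, the values of $f_{j+1}$ on all children of $Q$, and the number $\delta_j^{-d}\Delta_{\delta_j}^du(t)$. Each is a $d$-th difference quotient with step $\delta_j$ or $\delta_j/2$ and with nodes in $[t-h_j,t+h_j]$. By (4.1),
$$\text{each of these numbers is within }Cu^\#(t)\text{ of }d!\,c_{j,d}.\tag{4.3}$$
So we may take $w_j=\max_Q|f_{j+1}-f_j|$ on $Q$. Also $|f_0|\le C$, by the oscillation bound in Lemma 1.

*Hypothesis 2.* Let $g=F^c\circ T_t$. By (2.1), $|u_i(x)-g_i(x)|\le|x-t|^d$. By (O2), we can partition $\mathbb R$ into a bounded number of points and intervals on each of which every inequality
$$|g_i(x)-g_{i'}(x)|\le2|x-t|^d$$
holds throughout or fails throughout. If $u_i=u_{i'}$ somewhere on a piece, then the corresponding inequality holds on that whole piece.

On each piece, let $\tilde g=g_i$ for an index $i$ used by $u$ there. The chains of Lemma 1 give
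$$|u(x)-\tilde g(x)|\le2n|x-t|^d\qquad(x\in\mathbb R).$$
The function $\tilde g$ belongs to a fixed definable family, with the breakpoints and indices as additional parameters. Hence so does $\psi(\delta)=\delta^{-d}\Delta_\delta^d\tilde g(t)$. By (O2), the sequence $\psi_j=\psi(\delta_j)$ is monotone on a bounded number of blocks. It differs from $\delta_j^{-d}\Delta_{\delta_j}^du(t)$ by at most $2n(2d)^d$. So (4.3) gives $|f_j-\psi_j|\le W$.

Lemma 4 now gives $\|f^*\|_{q,\infty}\le C$. By (4.2) and (4.3), $\mathcal N_\sigma u(t(\omega))\le C\big(W(\omega)+f^*(\omega)\big)$ whenever $t(\omega)\in[0,1]$. The lower bound on the density completes the proof of Theorem A. ∎

## 5. Proofs of Corollary A′ and Theorem B

*Proof of Corollary A′.* (1) For $x\le t\le y$ we have $|u(y)-u(x)|\le(y-x)\mathcal N_1u(t)$. Averaging over $t$ gives
$$|u(y)-u(x)|\le\int_x^y\mathcal N_1u.$$
Here $q=1/(1-\alpha)>1$, so $\mathcal N_1u$ is integrable. Thus $u$ is absolutely continuous and $|u'|\le\mathcal N_1u$ almost everywhere.

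(2) Apply (1) to $u_i=F_i\circ a$ on each line parallel to a coordinate axis, and integrate the bounds for the distribution functions. This gives $\partial_ju_i\in L^{q,\infty}$ on the box. By Lemma 1, $u$ is absolutely continuous on each compact coordinate segment in $U$, with $|\partial_ju|\le\sum_i|\partial_ju_i|$ almost everywhere. The characterization of Sobolev functions by absolute continuity on lines gives the claim.

(3) By Lemma 1, $u$ is $\alpha$-Hölder. For $[t,t+mh]\subset I$ and $0<\vartheta<\min\{1,q/r\}$,
$$|\Delta_h^mu(t)|\le C\min\{h^\alpha,\ h^\sigma\mathcal N_\sigma u(t)\}\le Ch^{\alpha+\vartheta/q}\big(\mathcal N_\sigma u(t)\big)^\vartheta.$$
The last factor is in $L^r$ because $\vartheta r<q$. So $u$ belongs to the Besov space $B^{\alpha+\vartheta/q}_{r,\infty}(I)$, which embeds in $W^{\beta,r}(I)$ for $0<\beta<\alpha+\vartheta/q$. Now let $\vartheta\uparrow\min\{1,q/r\}$. ∎

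We recall Ostrowski's theorem [Os]. If $a,b$ lie in a fixed bounded subset of $\mathbb C^n$, then the roots of $P_a$ and $P_b$ can be paired, with multiplicities, at distance at most $C|a-b|^{1/n}$. We also use that sorting is $1$-Lipschitz on $\mathbb R^n$ in the maximum norm.

*Proof of Theorem B.* We may assume $R>0$. On the closed unit polydisc, let $F_1(b)\le\dots\le F_n(b)$ be the real parts of the roots of $P_b$. These functions are semialgebraic and $1/n$-Hölder.

The curve $b=(a_j/R^j)_j$ lies in the polydisc, and $\operatorname{Re}\lambda/R$ is a continuous selection of the $F_i\circ b$. Apply Theorem A and Corollary A′, and argue in the same way for the imaginary part. Finally,
$$R\,M_s(b)^{1/n}\le C\max_j\big(R^{n-j}M_s(a_j)\big)^{1/n}.\qquad∎$$

## 6. Proof of Theorem C

We first prove a local form of Gårding's convexity theorem. By Rellich's theorem [Re], a monic hyperbolic polynomial with real analytic coefficients on an open interval has a full system of real analytic roots.

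**Lemma 5.** *Let $Q(t,Z)$ be a polynomial that is monic in $Z$ and hyperbolic for $t\in[-1,1]$. Suppose its roots have modulus at most $B>0$ for all complex $|t|\le1$. Let $\zeta$ be an analytic root on $(-1,1)$ such that $\zeta(0)$ is the largest root of $Q(0,\cdot)$. Then*
$$\zeta(t)\ge\zeta(0)+\zeta'(0)t-12Bt^2\qquad\text{for }-\tfrac12\le t\le\tfrac12.$$

*Proof.* Let $\varphi(t,Z)$ be holomorphic. The maximum of $\operatorname{Im}\varphi(t,Z)$ over the roots $Z$ of $Q(t,\cdot)$ is continuous in $t$. Off a finite set it is locally a maximum of harmonic functions. So it is subharmonic.

In particular, the maximum of $|\operatorname{Im}Z|$ over the roots is subharmonic. It is at most $B$ on the upper unit half-disc and vanishes on the diameter. Hence every root satisfies
$$|\operatorname{Im}Z|\le\frac{2B}\pi\arg\frac{1+t}{1-t}\le2B\operatorname{Im}t\qquad(|t|\le\tfrac12,\ \operatorname{Im}t\ge0).$$

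Fix a real number $Z_0>\zeta(0)$. For $t\ne0$ in this smaller half-disc and any root $Z$,
$$\operatorname{Im}\frac{Z-Z_0}t\ge\frac{\operatorname{Im}t}{|t|^2}\big(Z_0-\operatorname{Re}Z-2B|t|\big).$$
The right side is nonnegative near $t=0$, by continuity of the roots and the choice of $Z_0$. It vanishes for real $t$. On $|t|=1/2$ it is at least $-12B\operatorname{Im}t$. By the maximum principle,
$$\operatorname{Im}\Big(\frac{Z-Z_0}t+12Bt\Big)\ge0$$
for all roots, throughout the smaller half-disc.

Let $Z_0\downarrow\zeta(0)$. The function $\phi(t)=(\zeta(t)-\zeta(0))/t+12Bt$ is holomorphic near the interval $(-\frac12,\frac12)$ and real on it. Just above the interval its imaginary part is nonnegative. By the Cauchy–Riemann equations, $\phi'\ge0$ on the interval. Thus $t(\phi(t)-\phi(0))\ge0$, which is the assertion. ∎

A Taylor polynomial of a hyperbolic family need not be hyperbolic. We repair it with the classical averaging operator of Jensen and de Bruijn [dB]. A related correction is used in Wakabayashi's proof of Bronshtein's theorem [Wa].

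**Lemma 6.** *Let $P(t,Z)$ be monic of degree $n$ and hyperbolic for $t\in[-1,1]$, with coefficients bounded by $C_0$ in $C^{2n-1,1}$. There is a polynomial $Q(t,Z)$, monic of degree $n$ in $Z$, with the following properties.*

1. *Its roots are bounded by $C$ for complex $|t|\le1$.*
2. *For $t\in[-1,1]$ it is hyperbolic, and its ordered roots differ from those of $P$ by at most $Ct^2$.*

*Here $C=C(n,C_0)$.*

*Proof.* Let $T(t,Z)$ be the Taylor polynomial of $P$ in $t$, at $0$, of degree $2n-1$. Its coefficients are real and differ from those of $P$ by $O(t^{2n})$. By Ostrowski's theorem there is $M=M(n,C_0)>0$ such that, for $t\in[-1,1]$, the roots of $T$ and $P$ can be paired at distance at most $\delta=Mt^2$. Put
$$Q(t,Z)=\tfrac12\big(T(t,Z+iMt^2)+T(t,Z-iMt^2)\big).$$
The coefficients of $Q$ are bounded for complex $|t|\le1$, which gives (1). Also $Q(0,\cdot)=P(0,\cdot)$. Fix a nonzero $t\in[-1,1]$ and suppress it from the notation.

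Let $Z=x+iy$ with $y>0$. For a real root $\xi$ of $T$ we have $|Z+i\delta-\xi|>|Z-i\delta-\xi|$. A pair of conjugate roots contributes a factor $f(Z)=(Z-\xi)^2+\eta^2$ with $|\eta|\le\delta$, and
$$|f(Z+i\delta)|^2-|f(Z-i\delta)|^2=8y\delta\big((x-\xi)^2+y^2+\delta^2-\eta^2\big)>0.$$
So $|T(Z+i\delta)|>|T(Z-i\delta)|$, and $Q(Z)\ne0$. Since $Q$ has real coefficients, it is hyperbolic.

If $Z$ is at distance at least $2n\delta$ from all roots of $T$, then
$$|Q(Z)/T(Z)-1|\le\big(1+\tfrac1{2n}\big)^n-1<1.$$
So along the segment from $T$ to $Q$, all roots stay in the union of the open discs of radius $2n\delta$ about the roots of $T$. The roots of $T$ and $Q$ can therefore be paired at distance at most $4n^2\delta$. This proves (2). ∎

*Proof of Theorem C.* Rescale $Z$ so that $R=1$. Restrict the coefficients to a segment $x_0+tv$, $|t|\le1$, with $x_0\in B_1$ and $|v|=1$. Take $Q$ from Lemma 6, with roots $\zeta_1,\dots,\zeta_n$. As in [BGLS], form
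$$Q_l(t,Z)=\prod_{J\subset\{1,\dots,n\},\ |J|=l}\Big(Z-\sum_{j\in J}\zeta_j(t)\Big).$$
By symmetry in the $\zeta_j$, this is a polynomial in $(t,Z)$. It satisfies the hypotheses of Lemma 5 with $B=C(n,D)$.

The largest root of $Q_l$ differs from $\Lambda=\lambda_1+\dots+\lambda_l$ by at most $Ct^2$. Lemma 5 therefore gives a real number $\xi$ with
$$\Lambda(x_0+tv)\ge\Lambda(x_0)+\xi t-Ct^2\qquad(|t|\le\tfrac12).$$
On each line in $B_1$, the function $\Lambda+C|x|^2$ is thus locally a supremum of affine functions. So it is convex. Each $\lambda_i$ is the difference of two consecutive sums $\Lambda$, and hence a difference of convex functions.

Now let $D=1$, and let $\lambda$ be a differentiable root. By what we have proved, the right derivatives $\partial^+\lambda_i$ exist and have locally bounded variation. At each point, $\lambda'$ equals one of them. By Darboux's theorem, $\lambda'(J)$ is an interval for each interval $J$. Hence
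$$\operatorname{osc}_J\lambda'\le\sum_i\operatorname{osc}_J\partial^+\lambda_i.$$
So $\lambda'$ has locally bounded variation, and $\lambda''$ is a Radon measure.

Fix $t_0$, and apply Lemma 6 at $t_0$, after rescaling if necessary. Then $\lambda(t_0+h)$ is within $Ch^2$ of one of finitely many analytic functions of $h$. For small $h$, only those with $1$-jet $\lambda(t_0)+\lambda'(t_0)h$ can occur. Therefore, at every $t_0$,
$$\int_0^h\lambda''\big([t_0-r,t_0+r]\big)\,dr=\lambda(t_0+h)+\lambda(t_0-h)-2\lambda(t_0)=O(h^2).$$
On the other hand, by differentiation of measures, $\lambda''([t_0-r,t_0+r])/r$ tends to $+\infty$ or to $-\infty$ at almost every $t_0$ with respect to the singular part of $|\lambda''|$. So the singular part vanishes, and $\lambda\in W^{2,1}_{\rm loc}$. ∎

## 7. Proof of Theorem D

We need a semialgebraic bi-Lipschitz embedding of an orbit space. For related embedding theorems see [EB].

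**Lemma 7.** *Let $V$ be a Euclidean space, $K\subset O(V)$ a compact group, and $\delta(x,y)=\operatorname{dist}(Kx,Ky)$. There is a $K$-invariant semialgebraic map $\Psi$ from $V$ to a Euclidean space, positively homogeneous of degree one, with $|\Psi(x)-\Psi(y)|\asymp\delta(x,y)$.*

*Proof.* Compact linear groups are real algebraic, so $\delta$ is semialgebraic. We use induction on $\dim V$, the case $V=0$ being trivial.

For a unit vector $e$, the stabilizer $K_e$ acts on $N_e=(T_eKe)^\perp=\mathbb Re\oplus N_e'$, where $N_e'=N_e\cap e^\perp$. Apply the induction hypothesis to $N_e'$ and add the coordinate along $e$. This gives a map $\Psi_e$ as in the lemma for the action of $K_e$ on $N_e$.

By the slice theorem, the formula $\psi_e(g(e+v))=\Psi_e(v)$, for $g\in K$ and small $v\in N_e$, defines an invariant semialgebraic map on a tube about $Ke$. It is locally Lipschitz, since $v$ can locally be chosen as a smooth function of the point. It satisfies $|\psi_e(x)-\psi_e(y)|\ge c\,\delta(x,y)$, because
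$$\delta(e+v,e+v')\le\operatorname{dist}(K_ev,K_ev').$$
Multiply $\psi_e$ by a piecewise linear cutoff function of $\delta(\cdot,e)$ that is supported in the tube and equals $1$ on a smaller open tube.

Finitely many of the smaller tubes cover the unit sphere. Let $\psi$ consist of the corresponding maps together with generators of $\mathbb R[V]^K$, which separate orbits. On the sphere, $\psi$ is invariant and Lipschitz, which gives the upper bound. Two points with small $\delta$ lie in a common smaller tube. The remaining pairs are uniformly separated by the generators, by compactness. So $|\psi(x)-\psi(y)|\asymp\delta(x,y)$ on the sphere.

Finally, take $\Psi(x)=|x|\,\big(1,\psi(x/|x|)\big)$ and $\Psi(0)=0$. ∎

*Proof of Theorem D.* Choose a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian product on $V$. By the Kempf–Ness theorem [KN], the real algebraic cone
$$\mathcal M=\{v\in V:\langle\xi v,v\rangle=0\text{ for all }\xi\in\operatorname{Lie}G\}$$
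meets each nonempty fiber of $\pi$ in exactly one $K$-orbit. In particular $\pi\ne0$ on $\mathcal M\setminus\{0\}$, so $\pi|_{\mathcal M}$ is proper by homogeneity.

Hence $F(\pi(v))=\Psi(v)$, for $v\in\mathcal M$, defines a continuous semialgebraic map on $\pi(V)$. By the Łojasiewicz inequality, it is $1/s$-Hölder on $\pi(\mathcal M\cap\{|v|\le1\})$ for some $s>1$. By homogeneity it is $1/s$-Hölder on every bounded subset of $\pi(V)$.

Let $O(t)=\mathcal M\cap\pi^{-1}(a(t))$. Corollary A′(1) and Lemma 7 give a nonnegative $w\in L^{s/(s-1),\infty}(I)$ with
$$\operatorname{dist}(O(x),O(y))\le\int_x^yw\qquad(x<y).$$
Let $(t_i)$ be a dyadic partition of $I$. Since $K$ acts by isometries, we can choose $v_i\in O(t_i)$ successively so that $|v_{i+1}-v_i|=\operatorname{dist}(O(t_i),O(t_{i+1}))$.

A diagonal argument gives points $v(t)\in O(t)$, for all dyadic $t$, with $|v(y)-v(x)|\le\int_x^yw$. The continuous extension of $v$ to $I$ is the required lift. ∎
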